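\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathring{\Gamma}}
\newcommand{\xo}{\mathring{x}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Cylinders over closed self-shrinkers]{{\L}ojasiewicz inequalities, uniqueness and splitting for cylinders over closed self-shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

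\begin{document}

\begin{abstract}
We study {\L}ojasiewicz inequalities for cylinders $\G\times\R^m$ over arbitrary closed self-shrinkers, in any codimension. We show that a distance inequality holds if and only if every formal deformation of the cylinder through shrinkers keeps its Euclidean factor. Under this condition, blowups are unique and nearby shrinkers split. The cross-section need not be rigid, and obstructions may occur at any order. The condition holds for Zhu's simply non-integrable cylinders, for all Clifford cylinders $\mathbb{S}^{k_1}\times\mathbb{S}^{k_2}\times\R^m$, and for cylinders over closed surfaces subject to one spectral assumption. For arbitrary closed embedded cross-sections, we prove uniqueness of blowups outside a subset of dimension $m-1$ of the corresponding singular stratum.
\end{abstract}
\maketitle

\section{Introduction}

A submanifold $\Sigma^n\subset\R^N$ is a (self-)shrinker if
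\[
\phi:=\frac{x^\perp}{2}-\bH=0,
\]
where $\bH$ is minus the trace of the second fundamental form $A$. Equivalently, $\Sigma$ is critical for the Gaussian area $F(\Sigma)=\int_\Sigma\rho$, where $\rho=(4\pi)^{-n/2}\e^{-|x|^2/4}$. If $M_t$, $t<t_0$, is a mean curvature flow (MCF), then its tangent flows at $(x_0,t_0)$ are the subsequential limits of the rescaled flow $\Sigma_s=\e^{s/2}(M_{t_0-\e^{-s}}-x_0)$, and they are shrinkers in a weak sense. One would like to know whether the limit depends on the subsequence, and which shrinkers lie near a given one. We consider these questions for cylinders
\[
\Gamma=\G\times\R^m\subset\R^{N-m}\times\R^m,\qquad x=(\xo,y),
\]
where $\G^k$ is a closed shrinker, $k,m\geq1$ and $n=k+m$.

Zhu \cite{Zhu} answered both questions when $\G$ is \emph{simply non-integrable}. That hypothesis prescribes all Jacobi fields of $\Gamma$ and requires an obstruction at second order. It forces $\G$ to be isolated modulo rotations, and it excludes every minimal submanifold of a sphere that is not totally geodesic. We replace it by the assumption that $\Gamma$ is \emph{formally split}: every formal power series of shrinkers starting at $\Gamma$ consists of cylinders. The definition and examples are in Section \ref{sec:fs}.

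We measure the failure of $\Sigma$ to split by its \emph{defect}. For an $m$-plane $P$ with orthonormal basis $e_j$, put
\[
\fd_P(\Sigma)^2=\sum_{j=1}^m\int_\Sigma|e_j^\perp|^2\rho,\qquad \fd(\Sigma)=\min_P\fd_P(\Sigma),\qquad \fd_0=\fd_{\R^m}.
\]

\begin{theorem}[Uniqueness of tangent flows]\label{thm:unique}
Let $\G$ be a closed shrinker, and suppose that one tangent flow of $M_t$ at $(x_0,t_0)$ is $\Gamma$ with multiplicity one. If $\G$ is not embedded, suppose also that the singularity is of type I. Then $\Gamma$ is the only tangent flow at $(x_0,t_0)$, provided that
\begin{enumerate}[(a)]
\item $\Gamma$ is formally split; or
\item $\int^\infty\fd(\Sigma_s)^p\,ds<\infty$ for some $p<\infty$.
\end{enumerate}
\end{theorem}

We say that $\Sigma$ is \emph{$\eta$-close} to $\Gamma$ if its part in $\{|\xo|,|y|<1/\eta\}$ is a normal graph over the corresponding part of $\Gamma$, with $C^2$ norm at most $\eta$. The entropy of $\Sigma$ is denoted by $\lambda(\Sigma)$.

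\begin{theorem}[Rigidity]\label{thm:rigid}
Suppose that $\Gamma$ is formally split. Given $\epsilon,\lambda_0,K>0$, there is $\eta>0$ with the following property. Let $\Sigma$ be a shrinker that is $\eta$-close to $\Gamma$ and has $\lambda(\Sigma)\leq\lambda_0$. If $\G$ is not embedded, assume also that $|A_\Sigma|\leq K$. Then $F(\Sigma)=F(\Gamma)$, and $\Sigma$ is a rotation of $\G'\times\R^m$, where $\G'$ is a closed shrinker within $C^2$ distance $\epsilon$ of $\G$.
\end{theorem}

In particular, a formally split cylinder is isolated modulo rotations whenever its cross-section is.

Our next result makes no assumption on the deformations of the cross-section. Let $\mathcal S_m$ be the set of points $x$ such that some tangent flow at $(x,t_0)$ splits off $\R^m$, and every tangent flow that does so is a multiplicity one cylinder over a closed embedded shrinker of dimension $n-m$. The axis and the cross-section are allowed to depend on the subsequence. The set $\mathcal S_m$ can have dimension $m$.

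\begin{theorem}[Uniqueness at most points]\label{thm:most}
The set of $x\in\mathcal S_m$ at which the tangent flow is not unique has Hausdorff dimension at most $m-1$.
\end{theorem}

These results rest on two {\L}ojasiewicz inequalities. Fix $r_0=\max_{\G}|\xo|+2\sqrt{n+1}+3$. Call $\Sigma$ an \emph{$(R,\epsilon)$-graph} if its part in the tube $\{|\xo|<r_0,\,|y|<R\}$ is a normal graph over $\Gamma\cap\{|y|<R\}$ with $C^2$ norm at most $\epsilon$. We consider submanifolds such that
\begin{equation}\label{eq:H}
\lambda(\Sigma)\leq\lambda_0,\qquad R\geq1/\epsilon,\qquad \Sigma\text{ is an $(R,\epsilon)$-graph},\qquad \fd_0(\Sigma)\leq\epsilon/R,
\end{equation}
and we set, with all integral norms weighted by $\rho$,
\[
\delta=\|\phi\|_{L^2(\Sigma)}+\e^{-(R-3)^2/8},\qquad \Omega_R=\{|\xo|<r_0-1,\ |y|<R-2\}.
\]

\begin{theorem}[{\L}ojasiewicz inequality of the first kind]\label{thm:first}
Suppose that $\Gamma$ is formally split. There are an integer $\nu\geq2$ and $\kappa>0$, and for each $\lambda_0$ there are $\epsilon,C>0$, such that \eqref{eq:H} implies:
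\begin{enumerate}[(a)]
\item $\fd(\Sigma)^\nu\leq C\delta$;
\item a rotation of $\Sigma$ agrees in $\Omega_R$ with an entire normal graph $\Gamma_U$, where $\|U\|_{C^2}\leq C\epsilon\leq1$, and there is a shrinker $\Gamma_V$ with $V$ independent of $y$ such that
\[
\|U-V\|_{W^{2,2}}\leq C\delta^\kappa.
\]
\end{enumerate}
Conversely, if either (a) or (b) holds in this sense for some positive exponent, then $\Gamma$ is formally split.
\end{theorem}

Thus formal splitting is the exact range of validity of the distance inequality. The gradient inequality has a version for every cross-section. By \cite{Sch}, there is $\theta_0>0$ such that $|F(\G')-F(\G)|\leq C\|\phi_{\G'}\|_{L^2}^{1+\theta_0}$ for all $\G'$ close to $\G$ in $C^{2,1/2}$.

\begin{theorem}[{\L}ojasiewicz inequality of the second kind]\label{thm:second}
Let $\G$ be any closed shrinker and let $p\geq2$ be an integer. There is $\theta\in(0,1/p]$, and for each $\lambda_0$ there are $\epsilon,C>0$, such that \eqref{eq:H} implies
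\[
|F(\Sigma)-F(\Gamma)|\leq C\big(\delta+\fd(\Sigma)^p\big)^{1+\theta}.
\]
For $p=2$ one may take $\theta=\min(\frac12,\theta_0)$. If $\Gamma$ is formally split and $p=\nu$, then the term $\fd(\Sigma)^p$ may be omitted.
\end{theorem}

For simply non-integrable $\G$ we have $\nu=2$ and $\theta_0=1$. This recovers the exponent $\frac32$ of \cite[Theorem 1.4]{Zhu}, without bounds on the derivatives of $A$ or exponential smallness of the graph. We do not recover the $L^q$ refinement in \cite[Theorem 1.3]{Zhu}, and our applications do not need it.

\subsection{Formally split cylinders}\label{sec:fs}

A \emph{formal graph} is a formal series $U(t)=\sum_{j\geq1}t^jU_j$, where each $U_j$ is a smooth normal field on $\Gamma$ that is polynomial in $y$. Its geometric quantities, such as $\phi$ and the normal projection, are formal series defined by Taylor expansion. We call $\Gamma$ \emph{formally split} if, for every formal graph with $\phi=0$, there are $e_1(t),\dots,e_m(t)\in\R^N[[t]]$ with
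\begin{equation}\label{eq:split}
e_j(0)=\partial_{y_j},\qquad e_j(t)^\perp=0.
\end{equation}

Here is a criterion. Let $\mathring L$ be the Jacobi operator of $\G\subset\R^{N-m}$ and let $E_b=\ker(\mathring L-\frac b2)$ for integers $b\geq0$. The space $E_1$ contains the translation fields $v^\perp$. Let $E_1'$ be their orthocomplement in $E_1$, and let $E'_b=E_b$ for $b\geq2$. We call $\G$ \emph{definite} if the forms
\[
Q_b(V)=\int_{\G}|V|^2\big(|\xo|^2-2k+4(b-1)\big)\rho,\qquad V\in E_b',\quad b\geq1,
\]
are all positive definite or all negative definite. Nothing is assumed about the space $E_0$ of Jacobi fields of $\G$.

\begin{theorem}\label{thm:examples}
The cylinder $\G\times\R^m$ is formally split for every $m$ in the following cases.
\begin{enumerate}[(a)]
\item $\G$ is definite. In this case Theorem \ref{thm:first} holds with $\nu=2$.
\item $\G$ is simply non-integrable.
\item $E_1$ consists of translations, and $|\xo|^2>2k-4$ almost everywhere on $\G$. The last condition is automatic for $k\leq2$.
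\item $\G=\mathbb S^{k_1}_{\sqrt{2k_1}}\times\mathbb S^{k_2}_{\sqrt{2k_2}}$, in any codimension.
\end{enumerate}
\end{theorem}

Cases (b) and (c) are instances of (a), but (d) is not. Indeed, if $\G$ is minimal in a sphere, then $Q_1\equiv0$ and the fields $\langle\xo,v\rangle\xo$ lie in $E_1$. These fields are all translations only if $\G$ is totally geodesic. The cross-sections in (d) are isolated by \cite{SZ}, so \emph{every Clifford cylinder is isolated modulo rotations and gives unique tangent flows}.

Some hypothesis is needed in Theorem \ref{thm:rigid}. If $\G$ consists of two orthogonal great circles in $\mathbb S^3_{\sqrt2}$, then tilting one component of $\G\times\R$ gives nearby shrinkers that do not split. We do not know whether $\Gamma$ is formally split for every \emph{connected} $\G$. Uniqueness at every point, for an arbitrary cross-section, therefore remains open.

\subsection{Background}

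Schulze \cite{Sch} proved uniqueness of closed tangent flows by the method of Simon \cite{Si83}. For round cylinders, rigidity is due to Colding, Ilmanen and Minicozzi \cite{CIM} and uniqueness to Colding and Minicozzi \cite{CM15,CM19}. Bamler and Lai \cite{BL} gave new proofs, together with expansions to arbitrary order. Uniqueness is also known for asymptotically conical shrinkers \cite{CS,LZ}. Recent preprints treat certain cylinders over minimal cones \cite{FH} and the first singular time of embedded surfaces in $\R^3$ \cite{OAI}. For cylinders over closed shrinkers, \cite{Zhu} is the most general result we know of. The compact Clifford shrinkers were shown to be isolated in \cite{ELS,SZ}.

The work closest to ours in method concerns Ricci flow. Li \cite{Li} proved uniqueness for cylinders over arbitrary compact positive Einstein manifolds, using a reduction and a radial obstruction from his work with Fang. That reduction is analytic in the Jacobi fields of the cross-section, of second order in the remaining ones, and cut off at a power of their size. Sections \ref{sec:reduction} and \ref{sec:entire} carry out the same type of construction for MCF to all orders, and our argument for the exponent $\min(\frac12,\theta_0)$ parallels \cite[Section 2]{Li}. The forms $Q_b$ are the counterpart of the radial obstruction. They come from an identity in the spirit of Giga and Kohn \cite{GK}. In the Einstein case the radial obstruction controls all growing Jacobi fields. As noted above, this fails for minimal submanifolds of spheres, which is why we need higher orders.

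The use of gaps in the singular set in Theorem \ref{thm:most} goes back to Simon \cite{Si95}, and the counting of scales follows Cheeger, Haslhofer and Naber \cite{CHN}.

\subsection{Technical overview}

Jacobi fields on $\Gamma$ grow polynomially, so the Lyapunov--Schmidt reduction is only a formal series. Its truncations are analytic, however, and they describe actual graphs up to any prescribed power of the defect. This gives Theorem \ref{thm:second}. The real Nullstellensatz for formal series then converts formal splitting into an obstruction of finite order $\nu$.

Since $\nu$ can be large, the exponents are too weak for the extension and improvement iteration as it is run in \cite{CM15,Zhu}. Instead we show directly that a flow of defect $\fd$ becomes graphical on a ball of radius $\Lambda\sqrt{\log(1/\fd)}$, after a waiting time that depends only on $\Lambda$. The cutoff error is then an arbitrarily high power of $\fd$, and no iteration is needed.

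\subsection{Outline of the paper}

Section \ref{sec:prelim} collects notation and identities. Section \ref{sec:cyl} contains the formal analysis and the proof of Theorem \ref{thm:examples}. We treat entire graphs in Section \ref{sec:entire} and pass to general submanifolds in Section \ref{sec:rot}. The {\L}ojasiewicz inequalities are proved in Section \ref{sec:loj}, and Theorems \ref{thm:unique}--\ref{thm:most} in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Submanifolds and flows are smooth, properly immersed, without boundary, and of bounded entropy. Type I means that $\sqrt{t_0-t}\,|A|$ is bounded, and in that case convergence to a tangent flow is convergence of immersions. We write $\|\cdot\|$ for the weighted $L^2$ norm, $|V|_2=|V|+|\nabla V|+|\nabla^2V|$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The drift Laplacian and the Jacobi operator are
\[
\cL=\Delta-\tfrac12\nabla_{x^\top},\qquad L=\cL+\tfrac12+\langle\,\cdot\,,A_{ij}\rangle A_{ij}.
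\]
We fix cutoff functions $\chi_r(y)$ with uniformly bounded $C^2$ norms, equal to $1$ for $|y|\leq r$ and supported in $|y|<r+1$.

\subsection{Graphs over the cylinder}

Normal fields on $\Gamma$ take values in $\R^{N-m}$. For $U$ small in $C^2$, let $X_U=x+U$ parametrise the graph $\Gamma_U$, and let $\mathsf P_U$ be the projection onto the normal space of $\Gamma$ along the tangent space of $\Gamma_U$. Put $\cM(U)=\mathsf P_U\phi_{\Gamma_U}$. The rescaled flow of graphs is $\partial_sU=\cM(U)$. Since $\mathsf P_U\partial_{y_j}=-\nabla_{y_j}U$, we have
\begin{equation}\label{eq:M}
\cM(U)=-\tfrac12\,y\cdot\nabla_yU+\mathsf P_U\big(\tfrac12(\xo+U)+g_U^{ij}\partial_i\partial_jX_U\big).
\end{equation}
The last term is analytic in $(U,\nabla U,\nabla^2U)$ and has no explicit dependence on $y$. The linearisation at $0$ is $L$ \cite[Proposition 3.1]{Zhu}. As the only unbounded term in \eqref{eq:M} is linear,
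\begin{equation}\label{eq:lip}
|\cM(U)-\cM(U')-L(U-U')|\leq C(\|U\|_{C^2}+\|U'\|_{C^2})\,|U-U'|_2 .
\end{equation}
The weighted area measures of $\Gamma_U$ and $\Gamma$ are uniformly comparable, so
\begin{equation}\label{eq:equiv}
\|\cM(U)\|\simeq\|\phi_{\Gamma_U}\|,\qquad \|\nabla_yU\|\simeq\fd_0(\Gamma_U).
\end{equation}

Let $\bar\cL=\Delta_y-\frac12y\cdot\nabla_y$. If $V$ is independent of $y$, then the linearisation at $V$ is
\begin{equation}\label{eq:sep}
\cM'(V)=\mathring L_V+\bar\cL,
\end{equation}
where $\mathring L_V$ is an operator on $\G$. To see this, note that $\mathsf P_U|_{\R^{N-m}}$ does not involve $\nabla_yU$. Also $g_U^{ij}\partial_i\partial_jX_U$ is the sum of the same expression on a slice, $\Delta_yU$, and terms at least quadratic in $(\nabla_yU,\nabla\nabla_yU)$.

Let $\mathcal H_b=\ker(\bar\cL+\frac b2)$ be the space of Hermite polynomials of degree $b$. Separation of variables gives
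\[
\cK:=\ker L=\bigoplus_{b\geq0}E_b\otimes\mathcal H_b,\qquad \ker(L-\tfrac12)=\bigoplus_{b\geq1}E_b\otimes\mathcal H_{b-1},
\]
and both spaces are finite dimensional. Let $\pi$ be the $L^2$ projection onto $\cK$. By \cite[Lemmas 2.2 and 4.2]{Zhu},
\begin{equation}\label{eq:ell}
\|(L+\pi)V\|\simeq\|V\|_{W^{2,2}}\qquad\text{for }V\in W^{2,2}.
\end{equation}

\subsection{The defect}

Let $e$ be a unit vector, $u=\langle x,e\rangle$ and $\psi=|x|^2-2n$. On any submanifold $\cL u=-\frac12u+\langle\phi,e\rangle$, and hence
\begin{equation}\label{eq:quad}
(\cL+1)(u^2-2)=2u\langle\phi,e\rangle-2|e^\perp|^2,\qquad(\cL+1)\psi=2\langle\phi,x\rangle .
\end{equation}
The symmetry of $\cL$ then gives, when $\phi\in L^2$,
\begin{equation}\label{eq:poh}
\int_\Sigma|e^\perp|^2\psi\,\rho=\int_\Sigma\langle\phi,\ \psi u\,e-(u^2-2)x\rangle\,\rho .
\end{equation}
From $\nabla^\perp e^\perp=-A(e^\top,\cdot)$, $\nabla^\perp x^\perp=-A(x^\top,\cdot)$ and the Codazzi equation we also have
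\begin{equation}\label{eq:trans}
Le^\perp=\tfrac12e^\perp-\nabla^\perp_{e^\top}\phi .
\end{equation}
Along a rescaled flow, a compactly supported ambient function $\zeta$ satisfies
\begin{equation}\label{eq:mono}
\frac{d}{ds}\int_{\Sigma_s}\zeta\rho=\int_{\Sigma_s}\big(\langle\nabla\zeta,\phi\rangle-\zeta|\phi|^2\big)\rho ,
\end{equation}
and $F(\Sigma_s)-F(\Sigma_{s'})=\int_s^{s'}\|\phi\|^2$.

\begin{lemma}\label{lem:slow}
Let $\Sigma_s$, $s\in[0,T]$, be a rescaled flow with entropy at most $\lambda_0$, and suppose that $h=F(\Sigma_0)-F(\Sigma_T)\leq1$. For all $m$-planes $P$ and all $s,s'\in[0,T]$,
\[
|\fd_P(\Sigma_s)^2-\fd_P(\Sigma_{s'})^2|\leq C(n,T,\lambda_0)\big(h^{1/2}+\|\phi_{\Sigma_s}\|+\|\phi_{\Sigma_{s'}}\|\big).
\]
\end{lemma}
\begin{proof}
We may assume $h>0$. Integrating \eqref{eq:quad} shows that $\int|e^\perp|^2\rho$ differs from $\int(1-u^2/2)\rho$ by at most $C\|\phi\|$. Let $\zeta$ be $1-u^2/2$, cut off between the radii $r=h^{-1/4}$ and $2r$. The cutoff changes the integral by at most $Cr^{-2}$. Since $|\nabla\zeta|\leq C\langle x\rangle$ and $|\zeta|\leq Cr^2$, \eqref{eq:mono} shows that $\int\zeta\rho$ varies by at most $C(h^{1/2}+r^2h)\leq Ch^{1/2}$.
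\end{proof}

\begin{lemma}\label{lem:centres}
If $\lambda(\Sigma)\leq\lambda_0$ and $|\xi|\leq\Lambda$, then
\[
\|\xi^\perp\|^4\leq C(n,\Lambda,\lambda_0)\Big(\big(F(\Sigma)-F(\Sigma-\xi)\big)_++\|\phi\|\Big).
\]
\end{lemma}
\begin{proof}
Let $\rho_\sigma(x)=\rho(x-\sigma\xi)$ for $\sigma\in[0,1]$. The first variation formula gives
\[
\frac{d}{d\sigma}F(\Sigma-\sigma\xi)=\int_\Sigma\big(\langle\phi,\xi\rangle-\tfrac\sigma2|\xi^\perp|^2\big)\rho_\sigma .
\]
Since $\int_\Sigma(\rho_\sigma^2/\rho+\rho^2/\rho_\sigma)\leq C$, Cauchy--Schwarz yields $\int|\phi|\rho_\sigma\leq C\|\phi\|$ and $\|\xi^\perp\|^4\leq C\int|\xi^\perp|^2\rho_\sigma$. Now integrate in $\sigma$.
\end{proof}

Define a symmetric matrix by $\langle\bD(\Sigma)v,w\rangle=\int_\Sigma\langle v^\perp,w^\perp\rangle\rho$. Then $\fd^2$ is the sum of the $m$ smallest eigenvalues of $\bD$, and in particular it is a Lipschitz function of $\bD$. Since $\G$ is closed, the kernel of $\bD(\Gamma)$ is exactly $\R^m$. Near $\bD(\Gamma)$, this sum and the corresponding spectral projection are therefore analytic.

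On a formal graph we define weighted integrals term by term. Each coefficient is a polynomial in $y$ times a Gaussian, so integration by parts is valid and \eqref{eq:poh} and \eqref{eq:trans} hold as identities of formal series. We obtain a series $\bD(t)$ and, by analyticity, a series $D(t)$ representing $\fd^2$. Applying the spectral projection and Gram--Schmidt to the $\partial_{y_j}$ gives orthonormal $e_j(t)\in\R^N[[t]]$ with
\begin{equation}\label{eq:frame}
D(t)=\sum_j\int|e_j(t)^\perp|^2\rho,\qquad \bD e_j=\sum_i\Big(\int\langle e_i^\perp,e_j^\perp\rangle\rho\Big)e_i .
\end{equation}

\begin{lemma}\label{lem:D}
A formal graph admits vectors as in \eqref{eq:split} if and only if $D(t)=0$.
\end{lemma}
\begin{proof}
If $D=0$, then the lowest order terms in \eqref{eq:frame} show that each $e_j^\perp$ vanishes. Conversely, vectors as in \eqref{eq:split} are annihilated by $\bD(t)$. Since $\bD(t)$ is invertible on the orthocomplement of the frame \eqref{eq:frame}, they lie in the span of that frame and form a basis for it. So $\bD(t)$ vanishes on this span, and $D=0$.
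\end{proof}

\subsection{Analytic and formal series}\label{sec:real}

We use three facts from \cite{Loj}. First, an analytic function $f$ satisfies $|f-f(0)|\leq C|\nabla f|^{1+\theta}$ near $0$, for some $\theta>0$. Second, an analytic map $G$ with $G(0)=0$ satisfies $\operatorname{dist}(\,\cdot\,,G^{-1}(0))\leq C|G|^\kappa$ near $0$, for some $\kappa>0$. Third, if $0$ lies in the closure of a semianalytic set, then some analytic arc starting at $0$ lies in the set for small $t>0$ (curve selection).

A \emph{formal arc} in $\R^d$ is an element of $(t\R[[t]])^d$, and $\ord$ denotes the order in $t$. We also use the real Nullstellensatz for formal series; see \cite[Chapter IV]{Ruiz}.

\begin{theorem}\label{thm:null}
Let $\mathcal I\subset\R[[a_1,\dots,a_d]]$ be an ideal. Suppose that a series $D$ vanishes on every formal arc on which $\mathcal I$ vanishes. Then $D^{2l}+h_1^2+\dots+h_r^2\in\mathcal I$ for some $l\geq1$ and some series $h_i$.
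\end{theorem}

\section{Analysis on a cylinder}\label{sec:cyl}

\subsection{Formal reduction}\label{sec:reduction}

Write $a\in\cK$ as $a=(\alpha,\beta)$, with $\alpha\in E_0$ and $\beta\in\bigoplus_{b\geq1}E_b\otimes\mathcal H_b$. A \emph{mixed series} is a formal series in $\beta$ whose coefficients are germs of analytic functions of $\alpha$. A subscript $p$ denotes its truncation to degree at most $p$ in $\beta$, which is analytic near $a=0$. Let $\mathcal P^j_d$ be the Banach space of normal fields that are polynomials of degree at most $d$ in $y$, with coefficients in $C^{j,1/2}(\G)$.

\begin{proposition}\label{prop:red}
There is a mixed series $U_a=U_\alpha+\sum_{|I|\geq1}\beta^IU_I(\alpha)$, vanishing at $a=0$, such that
\begin{equation}\label{eq:red}
\cM(U_a)+\pi U_a=a .
\end{equation}
Here $U_\alpha$ is independent of $y$, and each $U_I$ takes values in some $\mathcal P^2_d$. If $|I|=1$, then $U_I$ has zero Gaussian mean in $y$.
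\end{proposition}
\begin{proof}
On fields of Hermite degree $b$, the operator $L+\pi$ acts as $\mathring L-\frac b2$ plus the projection onto $E_b$. By Schauder theory it is an isomorphism $\mathcal P^2_d\to\mathcal P^0_d$ for every $d$. For $d=0$, the analytic inverse function theorem gives $U_\alpha$.

The coefficient of $\beta^I$ in \eqref{eq:red} reads $(\cM'(U_\alpha)+\pi)U_I=W_I(\alpha)$. If $|I|=1$, then $W_I$ is the corresponding basis vector of $\cK$. Otherwise, by \eqref{eq:M}, it is a polynomial in the 2-jets of the earlier $U_J$, with coefficients that are analytic in $\alpha$ and independent of $y$. So $W_I$ takes values in some $\mathcal P^0_d$. By \eqref{eq:sep}, $\cM'(U_\alpha)+\pi$ preserves Hermite degree. It is invertible from $\mathcal P_d^2$ to $\mathcal P_d^0$ for small $\alpha$, and the inverse is analytic in $\alpha$. This determines $U_I$ and proves the last claim.
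\end{proof}

Define the mixed series
\[
G(a)=a-\pi U_a=\cM(U_a)\in\cK,\qquad f(a)=F(\Gamma_{U_a}),\qquad D(a)=\fd(\Gamma_{U_a})^2 .
\]
Since $U_a=a+O(|a|^2)$, we have $G=O(|a|^2)$. Also $G(\alpha,0)\in E_0$, and the $E_0$ component of $G$ has no term linear in $\beta$. Thus
\begin{equation}\label{eq:G0}
|G(\alpha,0)|\leq|G_p(a)|+C|\beta|^2 .
\end{equation}
By the first variation formula, applied term by term, each partial derivative of $f$ is a linear combination of the components of $G$, with mixed series as coefficients. Hence
\begin{equation}\label{eq:gradf}
|\nabla f_p(a)|\leq C\big(|G_p(a)|+|\beta|^p\big).
\end{equation}
The Taylor coefficients of $U_a$ at $a=0$ are smooth by elliptic regularity. So every formal arc $a(t)$ gives a formal graph $U_{a(t)}$, on which $\ord\phi=\ord G(a(t))$.

\begin{proposition}\label{prop:order}
If $\Gamma$ is formally split, then there is an integer $\nu\geq2$ such that
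\begin{equation}\label{eq:arcs}
\ord G(a(t))\leq\tfrac\nu2\ord D(a(t))\qquad\text{for all formal arcs }a(t).
\end{equation}
For any such $\nu$ and any $p$, there is $C$ such that, near $a=0$,
\begin{equation}\label{eq:finite}
|D_p(a)|^{\nu/2}\leq C\big(|G_p(a)|+|\beta|^{p+1}\big).
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:D}, $D$ vanishes on every formal arc on which $G$ does. By Theorem \ref{thm:null}, some $D^{2l}+\sum h_i^2$ lies in the ideal generated by the components of $G$. The leading terms of a sum of real squares cannot cancel, so \eqref{eq:arcs} holds with $\nu=4l$.

If \eqref{eq:finite} fails, then the origin lies in the closure of the semianalytic set
\[
\big\{(a,z)\in\cK\times\R:\ z^4D_p(a)^{2\nu}>(|G_p(a)|^2+|\beta|^{2p+2})^2\big\}.
\]
Select an analytic arc in this set. Along it, $D_p$ has some finite order $q$. Since $z(0)=0$, both $G_p$ and $|\beta|^{p+1}$ have order greater than $\nu q/2\geq q$. Therefore $\ord D=q$ and $\ord G>\nu q/2$, contrary to \eqref{eq:arcs}.
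\end{proof}

\subsection{Definite cross-sections}

\begin{proof}[Proof of Theorem \ref{thm:examples}(a) and (c)]
Let $\G$ be definite. We claim that $\ord\phi\leq\ord D$ on every formal graph. This gives formal splitting, and also \eqref{eq:arcs} with $\nu=2$. The proof of Theorem \ref{thm:first} will apply to any $\nu$ satisfying \eqref{eq:arcs}.

Suppose that $\ord\phi>\ord D$. By \eqref{eq:frame}, $\ord D=2q$, where $q\geq1$ is the least order of the $e_j^\perp$. Choose $e=e_j$ with $e^\perp=t^qW+O(t^{q+1})$ and $W\neq0$. Then $W$ is a normal field on $\Gamma$, polynomial in $y$. By \eqref{eq:frame}, $\bD e=O(t^{2q})$, so $W$ is orthogonal to all translation fields. The coefficients of $t^q$ in \eqref{eq:trans} and of $t^{2q}$ in \eqref{eq:poh} give
\[
LW=\tfrac12W,\qquad\int_\Gamma|W|^2\psi\,\rho=0 .
\]
Hence $W=\sum_{b,i}V_{b,i}H_{b-1,i}$, where $V_{b,i}\in E_b'$ and the $H_{b-1,i}$ are the orthonormal products of one-variable Hermite polynomials. The recurrence for these polynomials gives
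\[
\int_{\R^m}H_{j,i}H_{j,i'}(|y|^2-2m)\rho=4j\,\delta_{ii'} .
\]
Write $\psi=(|\xo|^2-2k)+(|y|^2-2m)$. Terms with different $b$ do not interact: for the first summand the Hermite factors are orthogonal, and for the second the spaces $E_b$ are. So $\sum Q_b(V_{b,i})=0$. This forces $W=0$, a contradiction.

In case (c) we have $E_1'=0$, and for $b\geq2$ the weight in $Q_b$ is positive almost everywhere. So $\G$ is definite.
\end{proof}

A simply non-integrable shrinker \cite[Section 1.1]{Zhu} has, among other properties, $E_1'=0$, $E_2=\R\bH$, $E_b=0$ for $b\geq3$, and
\[
B_1:=\int_{\G}\big(\tr S^3-3\tr(SS')\big)\rho\neq0,\qquad S_{ij}=\langle A_{ij},\bH\rangle,\quad S'_{ij}=\langle\nabla_i^\perp\bH,\nabla_j^\perp\bH\rangle .
\]
It is connected, since $\dim E_2=1$. In additional ambient directions $\mathring L$ acts as $\cL+\frac12$, so these directions contribute only translations to the $E_b$ with $b\geq1$. Theorem \ref{thm:examples}(b) therefore follows from the next identity.

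\begin{lemma}
Every closed shrinker satisfies $Q_2(\bH)=-16B_1$.
\end{lemma}
\begin{proof}
We work on $\G$, with $\psi=|x|^2-2k$, and compute the $s^3$ coefficient $c$ of $F(\e^{s/2}\G)$ in two ways. The first variation formula gives
\[
\frac d{ds}F(\e^{s/2}\G)=-(\e^s-1)\int|\bH|^2\e^{ks/2-(\e^s-1)|x|^2/4}\rho,\qquad\text{so}\qquad 3c=\int|\bH|^2\big(\tfrac14\psi-\tfrac12\big)\rho .
\]

On the other hand, the graph of $s\bH$ has metric $(1-sS)^2+s^2S'$. The logarithm of its weighted area density has no linear term in $s$, and its cubic coefficient is $-\frac13\tr S^3+\tr(SS')$. So the $s^3$ coefficient of $F(\G_{s\bH})$ is $-B_1/3$. Next, the point of $\e^{s/2}\G$ lying over $x$ is the dilate of $\exp_x(-\frac s2x^\top+O(s^2))$. Thus $\e^{s/2}\G$ is the normal graph of $s\bH+s^2W+O(s^3)$, where
\[
W=\tfrac14\bH+\tfrac18A(x^\top,x^\top)=\tfrac14\bH-\tfrac14\nabla^\perp_{x^\top}\bH .
\]
Since $\mathring L\bH=\bH$, the second variation formula and an integration by parts give
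\[
3c=-B_1-3\int\langle W,\bH\rangle\rho=-B_1+\int|\bH|^2\big(\tfrac3{16}\psi-\tfrac34\big)\rho .
\]
Comparing the two expressions yields $-16B_1=\int|\bH|^2(\psi+4)\rho$.
\end{proof}

\subsection{Clifford cylinders}

\begin{proof}[Proof of Theorem \ref{thm:examples}(d)]
Let $\xi,\zeta$ be the position vectors of the two spheres, and put $r_i^2=2k_i$. The operator $L$ acts as $\cL+1$ on the coefficients of $\xi$ and $\zeta$, and as $\cL+\frac12$ in the remaining normal directions. The Laplace eigenvalues of each sphere are $0$, $\frac12$, and numbers greater than $1$. It follows that the Jacobi fields orthogonal to rotations are the fields $w_1\xi+w_2\zeta$ with
\begin{align*}
w_1&=\xi^TM\zeta+\zeta^TZy+y^TS_1y-2\tr S_1,\\
w_2&=\xi^TM\zeta+\xi^TYy+y^TS_2y-2\tr S_2 .
\end{align*}
Here $M,Y,Z$ are matrices and $S_1,S_2$ are symmetric matrices. The component $\alpha$ corresponds to $M$, and $\beta$ to $(Y,Z,S_1,S_2)$.

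The graph of $w_1\xi+w_2\zeta$ has metric $\sum(1+w_i)^2g_i+dy^2+\sum r_i^2dw_i^2$. Expanding its weighted area, the cubic term of $F$ is
\[
F_3=\sum_ir_i^2\int_\Gamma\Big(\tfrac16w_i^3-w_1|\nabla_\xi w_i|^2-w_2|\nabla_\zeta w_i|^2\Big)\rho .
\]
Let $\sigma_i=r_i^2/(k_i+1)$ be the mean square of a coordinate on the $i$th sphere, and put $\Xi=r_1^2\sigma_2Z^TZ-r_2^2\sigma_1Y^TY$. Only terms that are even in each of $\xi,\zeta,y$ contribute, and we find
\[
\frac{F_3}{F(\Gamma)}=\frac{32}3\sum_ir_i^2\tr S_i^3+4\tr\big((S_1-S_2)\Xi\big)-2(r_1^2+r_2^2)\sigma_1\sigma_2\tr(Y^TMZ).
\]
By the first variation formula, the quadratic part of $G$ is minus the gradient of the cubic term of $F|_\cK$.

Sun and Zhu \cite[Theorem 1.2]{SZ} proved that any submanifold close to $\G$ in $C^{2,1/2}$ is, after a rotation, the graph of a field $V$ with $\|V\|_{C^{2,1/2}}^3\leq C\|\phi\|_{C^{0,1/2}}$. If $\alpha$ is orthogonal to rotations, then $\G_{U_\alpha}$ is at distance at least $c|\alpha|$ from the rotations of $\G$, so $|G(\alpha,0)|\geq c|\alpha|^3$. By the rotation invariance of $F$, the rotational part of $G(\alpha,0)$ is $O(|\alpha||G(\alpha,0)|)$. Its $M$ component $g(M)$ therefore satisfies
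\begin{equation}\label{eq:g}
|g(M)|\geq c|M|^3,\qquad g(M)=c_1|M|^2M+c_2MM^TM+O(|M|^4).
\end{equation}
The expansion follows from equivariance under $O(k_1+1)\times O(k_2+1)$.

Now let $U(t)$ be a formal graph with $\phi=0$. A formal rotation $\exp(t^j\omega)$, with $\omega\in\mathfrak{so}(N)$, turns it into another such formal graph. This fixes $U_1,\dots,U_{j-1}$ and adds a rotation field to $U_j$. So we may assume that $a(t)=\pi U(t)$ is orthogonal to rotations. Equation \eqref{eq:red} has only one solution order by order, so $U(t)=U_{a(t)}$ and $G(a(t))=0$. Up to errors $O(|a|^2|\beta|)$, the $M$, $Y$, $S_1$ and $S_2$ components of this equation read
\begin{equation}\label{eq:system}
g(M)=c_3YZ^T,\qquad MZ=c_4Y(S_1-S_2),\qquad 8r_1^2S_1^2=-\Xi,\qquad 8r_2^2S_2^2=\Xi,
\end{equation}
with $c_3\neq0$.

Suppose that $q=\ord\beta$ is finite, and let $\mu=\ord M$. The first equation and \eqref{eq:g} give $3\mu\geq\min(2q,2\mu+q)$, and so $2\mu>q$. The errors in \eqref{eq:system} thus have order greater than $2q$. The second equation gives $\ord MZ\geq2q$, so $\ord g(M)Z>3q$ by \eqref{eq:g}. Denote the coefficients of $t^q$ by bars. Multiplying the first equation on the right by $Z$ gives $\bar Y\bar Z^T\bar Z=0$. Adding the last two equations gives $\bar S_1=\bar S_2=0$, and then $\bar Z^T\bar Z$ is a positive multiple of $\bar Y^T\bar Y$. Hence $\bar Y\bar Y^T\bar Y=0$, so $\bar Y=0$ and $\bar Z=0$. This contradicts the definition of $q$. Therefore $\beta(t)=0$, and $U(t)$ is independent of $y$.
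\end{proof}

\section{Estimates for entire graphs}\label{sec:entire}

In this section $\G$ is any closed shrinker and $p\geq2$ is fixed. We first realise the truncated series by actual graphs.

\begin{lemma}\label{lem:model}
For small $a\in\cK$ there is a normal field $\hat U_a$ with $\|\hat U_a\|_{C^2}\leq C|a|^{1/2}$ and $\|\hat U_a-U_\alpha\|_{W^{2,2}}\leq C|\beta|$, such that each of
\[
\|\cM(\hat U_a)-G_p(a)\|,\quad\|\cM(\hat U_a)+\pi\hat U_a-a\|,\quad|F(\Gamma_{\hat U_a})-f_p(a)|,\quad|\fd(\Gamma_{\hat U_a})^2-D_p(a)|
\]
is at most $C|\beta|^{p+1}$.
\end{lemma}
\begin{proof}
If $\beta=0$, take $U_\alpha$. Otherwise let $W=\sum_{1\leq|I|\leq p}\beta^IU_I(\alpha)$, so that $|W|_2\leq C|\beta|\langle y\rangle^d$ for some $d\geq1$. Put
\[
r=|\beta|^{-1/(2d)},\qquad \hat U_a=U_\alpha+\chi_rW .
\]
The first two bounds are immediate. Consider $\hat U_a$, $\cM(\hat U_a)$, and the integrands of $F$ and $\bD$ relative to the weighted measure of $\Gamma$. On $\{|y|\leq r\}$, Taylor's theorem shows that each differs from its truncated formal expansion by at most $C|\beta|^{p+1}\langle y\rangle^C$. On $\{|y|\geq r\}$ the difference is at most $C\langle y\rangle^C$, and $1\leq|\beta|\langle y\rangle^{2d}$ there, so a bound of the same form holds. Integrate, and use that $\fd^2$ is analytic in $\bD$.
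\end{proof}

\begin{theorem}\label{thm:entire}
There are $\epsilon_0,\kappa,C>0$ and $\theta\in(0,1/p]$ with the following properties. Let $\|U\|_{C^2}\leq\epsilon_0$, and put $\varphi=\|\cM(U)\|$ and $d=\fd_0(\Gamma_U)$.
\begin{enumerate}[(a)]
\item $|F(\Gamma_U)-F(\Gamma)|\leq C(\varphi+d^p)^{1+\theta}$. If $p=2$, one may take $\theta=\min(\frac12,\theta_0)$.
\item There is a shrinker $\Gamma_V$ with $V$ independent of $y$ and $\|U-V\|_{W^{2,2}}\leq C(\varphi+d)^\kappa$.
\item If $\nu\geq2$ satisfies \eqref{eq:arcs}, then $\fd(\Gamma_U)^\nu\leq C(\varphi+d^{p+1})$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $a=\pi U$. The Gaussian Poincar\'e inequality and \eqref{eq:equiv} give $|\beta|\leq Cd$. Put $\sigma=\varphi+d^{p+1}$. By Lemma \ref{lem:model}, the map $\cM+\pi$ takes values at $U$ and $\hat U_a$ that differ by at most $C\sigma$ in $L^2$. For small $\epsilon_0$, \eqref{eq:lip} and \eqref{eq:ell} then give
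\[
\|U-\hat U_a\|_{W^{2,2}}\leq C\sigma .
\]
By the same two estimates, $\|\cM\|\leq C\sigma$ on the segment from $U$ to $\hat U_a$. Integrating the first variation along the segment gives $|F(\Gamma_U)-F(\Gamma_{\hat U_a})|\leq C\sigma^2$. Also $|\bD(\Gamma_U)-\bD(\Gamma_{\hat U_a})|\leq C\sigma$. With Lemma \ref{lem:model} we obtain
\begin{equation}\label{eq:compare}
|G_p(a)|+|\fd(\Gamma_U)^2-D_p(a)|\leq C\sigma,\qquad|F(\Gamma_U)-f_p(a)|\leq C(\varphi^2+d^{p+1}).
\end{equation}

By \eqref{eq:gradf}, $|\nabla f_p(a)|\leq C(\varphi+d^p)$. The inequality in (a) follows from \eqref{eq:compare} and the gradient inequality for the analytic function $f_p$, after decreasing $\theta$ so that $\theta\leq1/p$.

If $p=2$, then \eqref{eq:G0} gives $|G(\alpha,0)|\leq C(\varphi+d^2)$. The definition of $\theta_0$ then gives $|f(\alpha,0)-f(0)|\leq C(\varphi+d^2)^{1+\theta_0}$. Since $f_2$ is quadratic in $\beta$, \eqref{eq:gradf} also gives
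\[
|f_2(a)-f(\alpha,0)|=\tfrac12\big|\beta\cdot\big(\nabla_\beta f_2(a)+\nabla_\beta f_2(\alpha,0)\big)\big|\leq Cd(\varphi+d^2)\leq C(\varphi+d^2)^{3/2}.
\]
This completes (a).

For (b), the distance inequality for $G(\cdot,0)$ gives a zero $\alpha_0$ with $|\alpha-\alpha_0|\leq C(\varphi+d)^\kappa$, where we may assume $\kappa\leq1$. Take $V=U_{\alpha_0}$, and compare $U$, $\hat U_a$, $U_\alpha$ and $V$ in turn. Finally, (c) follows from \eqref{eq:finite} and \eqref{eq:compare}, since $\nu\geq2$.
\end{proof}

\section{Rotation and cutoff}\label{sec:rot}

An $(R,\epsilon)$-graph may have other pieces at a bounded distance from the axis. We first show that these carry little Gaussian area.

\begin{lemma}\label{lem:mass}
Suppose that $\lambda(\Sigma)\leq\lambda_0$, $R\geq3$, and $|\xo|\leq r_0-2$ on $\Sigma\cap\Omega_R$. Then $\int_{\Sigma\setminus\Omega_R}\rho\leq C\delta^2$.
\end{lemma}
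\begin{proof}
The entropy bound gives
\begin{equation}\label{eq:tail}
\int_{\Sigma\cap\{|y|\geq R-2\}}\langle x\rangle^2\rho\leq C\e^{-(R-3)^2/4}.
\end{equation}
Let $\zeta(|\xo|)$ increase from $0$ to $1$ within the interval $(r_0-2,r_0-1)$. On its support $|x|^2\geq4n+4$, so
\[
\rho^{-1}\dv(x^\top\rho)=n-\tfrac12|x|^2+\langle x,\phi\rangle\leq|\phi|^2-1 .
\]
Multiply by $\zeta\rho$ and integrate by parts. On $\Sigma$, the gradient of $\zeta$ vanishes where $|y|<R-2$, so \eqref{eq:tail} gives $\int\zeta\rho\leq C\delta^2$.
\end{proof}

\begin{proposition}\label{prop:rot}
Assume \eqref{eq:H} with $\epsilon$ small. There are a rotation $\Theta$ and a compactly supported normal field $U$, with $\|U\|_{C^2}\leq C\epsilon$, such that $\Gamma_U$ agrees with $\Theta\Sigma$ in $\Omega_R$ and
\begin{gather*}
\|\cM(U)\|\leq C\delta,\qquad|F(\Sigma)-F(\Gamma_U)|\leq C\delta^2,\\
|\fd(\Sigma)^2-\fd(\Gamma_U)^2|+|\fd(\Sigma)^2-\fd_0(\Gamma_U)^2|\leq C\delta^2 .
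\end{gather*}
The constant $C$ does not depend on $\epsilon$ or $R$.
\end{proposition}
\begin{proof}
For $v\in\R^{N-m}$ we have $\|v^\perp\|\geq c|v|$ on $\Sigma$, because this holds on $\Gamma\cap\{|y|<1\}$. Let $P$ minimise $\fd_P(\Sigma)$, and write a unit vector in $P$ as $v+e$, with $v\in\R^{N-m}$ and $e\in\R^m$. Then
\[
c|v|\leq\|(v+e)^\perp\|+\|e^\perp\|\leq2\fd_0(\Sigma)\leq2\epsilon/R .
\]
So there is a rotation with $\Theta P=\R^m$ and $|\Theta-\mathrm{id}|\leq C\epsilon/R$. It moves the points of the tube by at most $C\epsilon$. Hence, in $\Omega_{R+1}$, $\Theta\Sigma$ is the graph of a field $U'$ with $\|U'\|_{C^2}\leq C\epsilon$. Put $U=\chi_{R-2}U'$.

Since $|\cM(U)|\leq C\langle x\rangle$, the first estimate follows from \eqref{eq:tail} on $\Gamma$. By Lemma \ref{lem:mass}, the values of $F$ and $\bD$ on $\Theta\Sigma$ and $\Gamma_U$ differ by at most $C\delta^2$. The other estimates follow, because $\fd_0(\Theta\Sigma)=\fd(\Sigma)$.
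\end{proof}

\section{{\L}ojasiewicz inequalities}\label{sec:loj}

In proving the inequalities we may assume $\delta\leq1$. The field $U$ from Proposition \ref{prop:rot} then satisfies the hypothesis of Theorem \ref{thm:entire}, with
\begin{equation}\label{eq:input}
\varphi\leq C\delta,\qquad d\leq\fd(\Sigma)+C\delta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Take $\nu$ as in \eqref{eq:arcs} and put $p=\nu$. Theorem \ref{thm:entire}(c) gives
\[
\fd(\Sigma)^\nu\leq C\big(\delta+\fd(\Sigma)^{\nu+1}\big).
\]
Since $\fd(\Sigma)\leq\epsilon$, the last term can be absorbed. This proves (a), and (b) then follows from Theorem \ref{thm:entire}(b).

We turn to the converse. If (b) holds, then Lemma \ref{lem:mass} gives $\fd(\Sigma)\leq C(\|\nabla_yU\|+\delta)\leq C(\delta^\kappa+\delta)$. So we may assume (a), with some $\nu\geq2$. Let $U(t)$ be a formal graph with $\phi=0$. Fix $j$, and let $l\geq1$ bound the degrees of $U_1,\dots,U_j$. For small $t>0$ put $R=t^{-1/(2l)}$, and let $\Sigma$ be the graph of $\chi_R\sum_{i\leq j}t^iU_i$. Its $C^2$ norm is $O(t^{1/2})$ and $\fd_0(\Sigma)=O(t)$, so \eqref{eq:H} holds for a fixed $\lambda_0$. As in Lemma \ref{lem:model}, we have $\delta=O(t^{j+1})$, and $\fd(\Sigma)^2$ agrees with the Taylor polynomial of $D(t)$ of degree $j$ up to $O(t^{j+1})$. Hence $\ord D\geq2(j+1)/\nu$. As $j$ is arbitrary, $D=0$, and Lemma \ref{lem:D} applies.
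\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
Combine Theorem \ref{thm:entire}(a), Proposition \ref{prop:rot} and \eqref{eq:input}. The last assertion follows from Theorem \ref{thm:first}(a).
\end{proof}

\section{Applications}\label{sec:app}

Fix $\lambda_0$ and $K$. A rescaled flow is \emph{admissible} if its entropy is at most $\lambda_0$ and, when $\G$ is not embedded, $|A|\leq K$. We use the following consequence of White's regularity theorem \cite{Wh}: smooth flows that converge weakly to a smooth embedded flow of multiplicity one, on an open time interval, converge locally smoothly there.

We also use \emph{forward stability}. Consider a sequence of MCFs on $[t_1,t_2]\subset(-\infty,0)$ whose rescalings are admissible. If they converge locally smoothly to $\sqrt{-t}\,\Gamma$ at $t=t_1$, then they do so on $[t_1,t_2]$. Indeed, on each compact set the curvatures are eventually bounded by a fixed constant for a fixed short time. This holds by assumption, or by pseudolocality \cite[Section 7]{CY} when $\G$ is embedded. Any limit is then a complete flow of bounded curvature, and such flows are determined by their initial data \cite[Theorem 1.1]{CY}. Finitely many repetitions reach $t_2$.

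\subsection{Extension step}

\begin{proposition}\label{prop:ext}
Given $\epsilon>0$ and $T\geq2$, there is $\eta>0$ with the following property. Let $\Sigma_s$, $s\in[0,T]$, be an admissible flow that is $\eta$-close to $\Gamma$, and suppose that
\[
\int_0^1\fd_0(\Sigma_s)^2\,ds\leq\omega,\qquad0<\omega\leq\eta .
\]
Then $\Sigma_s$ is an $(\e^{s/2}\sqrt{\log(1/\omega)},\epsilon)$-graph for all $s\in[1,T]$.
\end{proposition}
\begin{proof}
Take a sequence of such flows with $\eta_i\to0$. Let $M^i_t$, $t\in[-1,-\e^{-T}]$, be the unrescaled flows and put $r_i=\sqrt{\log(1/\omega_i)}$. It suffices to show that $M^i_t-y_i\to\sqrt{-t}\,\Gamma$ locally smoothly for $t\in[-\e^{-1},-\e^{-T}]$, whenever $y_i\in\R^m$ and $|y_i|\leq r_i$. By forward stability, it is enough to prove this at one time $t\leq-\e^{-1}$, which may depend on $i$. Write $y_i=|y_i|e$, where $e$ is a unit vector depending on $i$, and fix $\varrho>0$. For $t\in[-1,-\e^{-1}]$ the Gaussian weight on $B_{r_i+\varrho}$ is at least $c_\varrho\omega_i^{3/4}$, since $\e<3$. Hence
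\begin{equation}\label{eq:unweighted}
\int_{-1}^{-1/\e}\int_{M^i_t\cap B_{r_i+\varrho}}|e^\perp|^2\leq C_\varrho\,\omega_i^{1/4}.
\end{equation}

Suppose that $\G$ is embedded. For $\zeta\in C_c^\infty(B_\varrho)$ and $\zeta_\sigma=\zeta(\cdot-\sigma e)$, the divergence theorem gives
\begin{equation}\label{eq:shift}
\frac d{d\sigma}\int_{M_t}\zeta_\sigma=-\int_{M_t}\langle\nabla\zeta_\sigma+\zeta_\sigma\bH,\ e^\perp\rangle .
\end{equation}
The entropy bound and the evolution of area bound the spacetime integral of $1+|\bH|^2$ over any ball of radius $\varrho$. So \eqref{eq:unweighted} and Cauchy--Schwarz give
\[
\int_{-1}^{-1/\e}\Big|\int_{M^i_t-y_i}\zeta-\int_{M^i_t}\zeta\,\Big|\,dt\leq C_\zeta\, r_i\,\omega_i^{1/8}\to0 .
\]
The translated flows therefore converge weakly to $\sqrt{-t}\,\Gamma$ on $(-1,-\e^{-1})$. By White's theorem they converge smoothly.

If $\G$ is not embedded, choose $s_i\in[\frac12,1]$ with $\fd_0(\Sigma^i_{s_i})^2\leq2\omega_i$. At the corresponding time, the inner integral in \eqref{eq:unweighted} is at most $C_\varrho\omega_i^{1/4}$, and all derivatives of $A$ are bounded by interior estimates. Interpolation on intrinsic balls gives $|e^\perp|+|\nabla e^\perp|\leq C_\varrho\omega_i^c$ in $B_{r_i+\varrho-1}$, for some $c>0$. Follow the tangent field $e^\top=e-e^\perp$ for time $|y_i|$. On bounded sets, this diffeomorphism differs from translation by $y_i$ by $O(r_i\omega_i^c)\to0$ in $C^1$. The analogous statement holds for its inverse near $y_i$. So the translated slices converge to the cylinder in $C^1$, and hence smoothly. These identifications with $\Gamma$ depend continuously on $y_i$, so the resulting local graphs patch together.
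\end{proof}

\begin{proposition}\label{prop:discrete}
Let $\G$ be any closed shrinker, let $p\geq2$ be an integer, and put $T=1+\log(10p)$. There are $\eta,C>0$ with the following property. Let $\Sigma_s$, $s\in[0,T]$, be an admissible flow that is $\eta$-close to $\Gamma$. For $s\in[T-1,T]$, put $\sigma=\|\phi_{\Sigma_s}\|+(F(\Sigma_0)-F(\Sigma_T))^{1/2}$. Then, with $\theta$ as in Theorem \ref{thm:second},
\[
|F(\Sigma_s)-F(\Gamma)|\leq C\big(\sigma+\fd(\Sigma_s)^p\big)^{1+\theta}.
\]
If $\Gamma$ is formally split and $p=\nu$, then also $\fd(\Sigma_s)^p\leq C\sigma$.
\end{proposition}
\begin{proof}
We may assume $\sigma\leq\eta$, since otherwise we can enlarge $C$. Let $d=\fd(\Sigma_s)$. As $\eta\to0$ we have $\bD(\Sigma_s)\to\bD(\Gamma)$, so $d\to0$ and the minimising plane tends to $\R^m$. After a small rotation of the flow we may thus assume that $\fd_0(\Sigma_s)=d$. The rotated flow is $\eta'$-close to $\Gamma$, where $\eta'\to0$ as $\eta\to0$.

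By Lemma \ref{lem:slow}, $\int_0^1\fd_0^2\leq\omega:=d^2+C\sigma$. (If this vanishes, take any small $\omega>0$ and let $\omega\to0$ at the end.) By Proposition \ref{prop:ext}, $\Sigma_s$ is an $(R,\epsilon)$-graph with $R^2=10p\log(1/\omega)$. For small $\eta$ we have $d\leq\omega^{1/2}\leq\epsilon/R$, so \eqref{eq:H} holds. Moreover
\[
\delta\leq\sigma+\e^{-R^2/10}=\sigma+\omega^p\leq C(\sigma+d^{2p}).
\]
Theorem \ref{thm:second} gives the first claim. In the formally split case, Theorem \ref{thm:first}(a) gives $d^p\leq C(\sigma+d^{2p})$, and we absorb the last term.
\end{proof}

\subsection{Uniqueness of blowups}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
In case (a), take $p=\nu$ and $b(s)=0$. In case (b), increase $p$ to an integer $p\geq2$ and take $b(s)=\fd(\Sigma_s)^p$. Let $T$ and $\eta$ be as in Proposition \ref{prop:discrete}. The function $g(s)=F(\Sigma_s)-F(\Gamma)$ decreases to $0$.

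Suppose that $\Sigma_s$ is $\eta$-close to $\Gamma$ on $[\tau,\tau')$, where $\tau$ is large. Let $I_j=[\tau+jT,\tau+(j+1)T]$, and put
\[
g_j=g(\tau+jT),\qquad h_j=g_j-g_{j+1},\qquad b_j=\int_{I_j}b .
\]
At some time in the last unit of $I_j$ we have $\|\phi\|+b\leq h_j^{1/2}+b_j$. If $I_j\subset[\tau,\tau')$, then Proposition \ref{prop:discrete} at that time gives $g_{j+1}\leq C(h_j^{1/2}+b_j)^{1+\theta}$. If also $b_j<h_j^{1/2}$, then $g_j\leq Ch_j^{(1+\theta)/2}$. With $\gamma=\theta/(1+\theta)$, concavity gives
\[
h_j^{1/2}\leq Ch_j\,g_j^{\gamma-1}\leq C(g_j^\gamma-g_{j+1}^\gamma).
\]
Otherwise $h_j^{1/2}\leq b_j$. A final incomplete interval contributes at most $(Tg(\tau))^{1/2}$ to $\int\|\phi\|$. Summing, we obtain
\begin{equation}\label{eq:length}
\int_\tau^{\tau'}\|\phi\|\,ds\leq Cg(\tau)^\gamma+C\int_\tau^\infty b\,ds .
\end{equation}

Choose $\tau_i\to\infty$ such that $\Sigma_{\tau_i+s}\to\Gamma$ locally smoothly. Let $[\tau_i,\tau_i')$ be the maximal interval of $\eta$-closeness, and suppose that $\tau_i'<\infty$ for all $i$ in a subsequence. By \eqref{eq:length} and \eqref{eq:mono}, $\Sigma_{\tau_i'+s}\to\Gamma$ as measures for every $s$. We claim that the convergence is smooth, which contradicts maximality.

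For embedded $\G$ this is White's theorem. In the type I case, a subsequence converges smoothly to a shrinker $\Sigma'$. The graph functions satisfy $\partial_sU=\cM(U)$, so \eqref{eq:length} shows that $\Sigma'$ agrees with $\Gamma$, as an immersion, where $|\xo|,|y|<1/\eta$. By analyticity, $\partial_{y_j}^\perp=0$ on the components that meet this region, so these components form $\Gamma$. There are no others, since $F(\Sigma')=F(\Gamma)$. This proves the claim.

Hence $\tau_i'=\infty$ for large $i$, and $\int^\infty\|\phi\|\,ds<\infty$. By \eqref{eq:mono}, the area measures of $\Sigma_s$ converge as $s\to\infty$, and the limit must be $\Gamma$. The argument for the claim shows that this convergence is smooth.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Apply Proposition \ref{prop:discrete} to the static flow $\Sigma$, for which $\sigma=0$. We obtain $\fd(\Sigma)=0$ and $F(\Sigma)=F(\Gamma)$. So, after a small rotation, $\Sigma$ is invariant under translations along $\R^m$. For small $\eta$ it is then an $(R,\epsilon)$-graph for every $R$, with graph function independent of $y$. Letting $R\to\infty$ in Lemma \ref{lem:mass} shows that $\Sigma$ has no points outside this graph.
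\end{proof}

\subsection{Uniqueness at most points}

\begin{proof}[Proof of Theorem \ref{thm:most}]
By Schulze's inequality, $F$ is locally constant on the space of closed embedded shrinkers, which is second countable. So the Gaussian density takes countably many values on $\mathcal S_m$. It suffices to treat the set $S\subset\mathcal S_m$ where it has a given value $\vartheta$.

Let $T$ correspond to $p=5$ in Proposition \ref{prop:discrete}. Fix $0<\gamma<\e^{-T/2}$ and put $s_j=2j\log(1/\gamma)$, so that $s_{j+1}>s_j+T$. Call $j$ \emph{spanning} for $x\in S$ if $S\cap B_{\gamma^j}(x)$ is not contained in the $\gamma^{j+1}$-neighbourhood of any $(m-1)$-plane through $x$.

\emph{Step 1: if the spanning indices of $x$ have positive lower density, then the tangent flow at $x$ is unique.} Let $\Sigma_s$ be the rescaled flow at $(x,t_0)$, and let $j$ be large and spanning. There are $\xi_1,\dots,\xi_m\in\gamma^{-j}(S-x)\cap B_1$, each at distance at least $\gamma$ from the span of its predecessors. Let $P_j$ be their span. The translate $\Sigma_s-\e^{(s-s_j)/2}\xi_i$ is the rescaled flow at another point of $S$, so its Gaussian area is at least $\vartheta$. Lemma \ref{lem:centres} gives
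\begin{equation}\label{eq:span}
\fd_{P_j}(\Sigma_s)^4\leq C\big(F(\Sigma_s)-\vartheta+\|\phi_{\Sigma_s}\|\big),\qquad s\in[s_j,s_j+T].
\end{equation}

The integral of the right side over this interval tends to $0$. By \eqref{eq:shift}, every limit of the flows $\Sigma_{s_j+s}$ along spanning indices splits off $\R^m$. Since $x\in\mathcal S_m$, each limit is a multiplicity one cylinder over a closed embedded shrinker, with Gaussian area $\vartheta$. The set of these limits is weakly compact. By White's theorem, each limit has a weak neighbourhood in which Proposition \ref{prop:discrete}, with that limit as the model, applies to our flows for large $j$. A finite subcover gives constants $C$ and $\theta\leq\frac15$ that work for all large spanning $j$.

Put $g_j=F(\Sigma_{s_j})-\vartheta$ and $h_j=g_j-g_{j+1}$. Choose $s\in[s_j+T-1,s_j+T]$ with $\|\phi\|^2\leq h_j$, and let $d=\fd(\Sigma_s)$. Then
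\[
g_{j+1}\leq F(\Sigma_s)-\vartheta\leq C(h_j^{1/2}+d^5)^{1+\theta}.
\]
By \eqref{eq:span}, $d\to0$ and $d^4\leq C(h_j^{1/2}+d^5)$. Hence $d^4\leq Ch_j^{1/2}$, and so $g_j\leq Ch_j^{(1+\theta)/2}$.

We may assume that all $g_j$ are positive, since otherwise the flow is eventually static. With $\mu=\frac{1-\theta}{1+\theta}<1$, we obtain $g_{j+1}^{-\mu}-g_j^{-\mu}\geq c>0$ for all large spanning $j$. The left side is nonnegative for every $j$, so positive lower density gives $g_j\leq Cj^{-1/\mu}$. Then
\[
\sum_{J\leq j<2J}h_j^{1/2}\leq(Jg_J)^{1/2}\leq CJ^{(1-1/\mu)/2}.
\]
Summing over dyadic $J$ gives $\int^\infty\|\phi\|\,ds<\infty$, and uniqueness follows from \eqref{eq:mono}.

\emph{Step 2: covering the remaining points.} Fix a unit ball $B$ and $\epsilon>0$. For $I\subset\{0,\dots,J-1\}$, let $S_I$ be the set of points of $S\cap B$ whose spanning indices below $J$ are exactly those in $I$. If $x\in S_I$ and $j<J$, then $S_I\cap B_{\gamma^j}(x)$ can be covered by $C_N\gamma^{-N}$ balls of radius $\gamma^{j+1}$ centred on $S_I$. If $j\notin I$, then $C_N\gamma^{1-m}$ balls suffice. There are $2^J$ choices of $I$. By induction on $j$, the points of $S\cap B$ with at most $\epsilon J$ spanning indices below $J$ are covered by
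\[
(2C_N)^{J+1}\gamma^{-(m-1+N\epsilon)J}
\]
balls of radius $\gamma^J$. By Step 1, each point of non-uniqueness has this property for infinitely many $J$. These points therefore form a set of Hausdorff dimension at most
\[
m-1+N\epsilon+\frac{\log(2C_N)}{\log(1/\gamma)} .
\]
Let $\epsilon\to0$ and $\gamma\to0$.
\end{proof}

\end{document}
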